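\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The free space over the Heisenberg group]{Universality of the Lipschitz-free space over the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite-dimensional normed space is isomorphic, with absolute constants, to a complemented subspace of the Lipschitz-free (i.e.\ transportation cost) space over the three-dimensional Heisenberg group. In particular, this space has no finite cotype. The same follows for all non-abelian Carnot groups. The spaces of Lipschitz functions on these groups are mutually isomorphic and fail the approximation property.
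\end{abstract}

\maketitle

\section{Introduction}

Our goal is Theorem~\ref{th_main}, according to which the transportation cost norm over the first Heisenberg group $\HH$ is locally as complicated as a norm can be. Namely, the identity of every finite-dimensional normed space factors through the Lipschitz-free space $\F(\HH)$ with an absolute constant. Hence $\F(\HH)$ has no finite Rademacher cotype, and all finite metric spaces embed almost isometrically in the $1$-Wasserstein space over $\HH$.

The problem of deciding which metric spaces $M$ have a free space $\F(M)$ of finite cotype goes back to J.~Bourgain~\cite{Bou}. He found the spaces $\ell_\infty^k$ in free spaces over Hamming cubes of growing dimension, and asked what happens for the Euclidean square. A.~Andoni, A.~Naor and O.~Neiman~\cite{ANN} embedded the $1/p$-snowflakes of all finite metric spaces in the $p$-Wasserstein space over $\R^3$ when $p>1$, and left open the case $p=1$ in any fixed dimension. Recently, finite cotype has been established for free spaces over Laakso graphs~\cite{DJKOS} and over snowflakes~\cite{Snow}, while isometric copies of $\ell_\infty^k$ have been found over specially constructed finite metric spaces~\cite{Hal}. We know of no published example of a doubling space whose free space has no finite cotype. About $\F(\HH)$ it was known that it does not embed in $L^1$, since $\HH$ itself does not~\cite{CK}; see~\cite{NS,GORY} for the Euclidean counterpart of this weaker property.

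Among non-abelian Carnot groups, $\HH$ is the decisive case, because it is a subquotient of each of them (Corollary~\ref{co_groups}). It is also the one which leaves the least room for a construction: its center is one-dimensional, and it contains neither horizontal surfaces nor three-dimensional abelian subgroups. We make no claim about Euclidean spaces.

The proof has the following scheme. We draw a given finite metric space in $\HH$, replacing each of its points by a connected set made of horizontal segments in two directions. Two such sets come close to each other at the prescribed distance. If transport along the segments were free of charge, we would be done. To make it so, we repeat the drawing at $n$ scales along the segments of one direction. The transports at different scales then run along the same curves and are mutually orthogonal, so their total cost is of order $\sqrt n$ instead of $n$. This is done for the first direction in Section~\ref{sec_circ} and for the second one in Section~\ref{sec_nest}. Drawing a complete graph by curves in a three-dimensional space is also the starting point of~\cite{ANN}. Regarding derivatives along nested curves as a martingale is a familiar device in the study of diamond and Laakso graphs (see e.g.~\cite{Pis}).

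An application to the isomorphic classification of spaces of Lipschitz functions on groups, a subject taken up in~\cite{CCD}, is given in Appendix~\ref{sec_lip}.

\section{Notation and preliminaries}

All normed spaces are real. The Lipschitz constant of a map $f$ is denoted by $\Lip f$, the Dirac measure at $p$ by $\delta_p$, and the image of a measure $\mu$ under a map $T$ by $T_\#\mu$.

\subsection{Free spaces}

For a metric space $M$, the space $\F(M)$ is the completion of the finitely supported signed measures of total mass zero with respect to the norm
\[
\|\mu\|:=\sup\Big\{\int f\,d\mu\,:\, f\colon M\to\R,\ \Lip f\le 1\Big\}.
\]
It contains all compactly supported finite signed measures of total mass zero. Its dual is the space $\Lip_0(M)$ of Lipschitz functions vanishing at a base point. If $M'\subset M$, then $\F(M')\subset\F(M)$ isometrically. A Lipschitz map $\Psi$ from $M$ to a Banach space induces the operator $\mu\mapsto\int\Psi\,d\mu$ on $\F(M)$, whose norm is $\Lip\Psi$.

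We will use the extension theorem of Lee and Naor~\cite{LN}: \emph{if $M'\subset M$ is doubling, then every Lipschitz map from $M'$ to a Banach space extends to $M$, its Lipschitz constant being multiplied by a factor which depends only on the doubling constant of $M'$.}

\begin{definition}\label{def_univ}
A normed space $E$ \emph{factors through} $\F(M)$ with constant $C$, if there are operators $U\colon E\to\F(M)$ and $V\colon\F(M)\to E$ with $VU=\id$ and $\|U\|\,\|V\|\le C$. We call $M$ \emph{universal}, if all finite-dimensional normed spaces factor through $\F(M)$ with a common constant.
\end{definition}

\begin{remark}\label{rem_pert}
If $\|VU-\theta\,\id\|\le\theta/2$ for some $\theta>0$, then replacing $V$ by $(VU)^{-1}V$ gives a factorization with constant $2\|U\|\,\|V\|/\theta$. In particular, if a finite-dimensional $E$ factors through $\F(M)$ with constant $C$, then it factors with constant $3C$ through $\F(M')$ for some finite $M'\subset M$. Indeed, $U$ can be approximated by operators whose values are finitely supported.
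\end{remark}

\begin{lemma}\label{lm_reduce}
Each of the following conditions implies that $M$ is universal.
\begin{itemize}
\item[(i)] The spaces $\F(S)$, where $S$ is a finite metric space, factor through $\F(M)$ with a common constant.
\item[(ii)] The finite subsets of some universal doubling space embed in $M$ with uniformly bounded bi-Lipschitz distortion (rescaling being allowed).
\end{itemize}
\end{lemma}

\begin{proof}
By~\cite{GK}, for a separable Banach space $E$ the operator $\F(E)\to E$ induced by the identity has a linear right inverse of norm one. Hence, by Remark~\ref{rem_pert}, a finite-dimensional $E$ factors with constant $3$ through $\F(S)$ for some finite $S\subset E$. This settles~(i).

In case~(ii), $E$ factors through $\F(M')$ for a finite subset $M'$ of the doubling space. Embed $M'$ in $M$, and extend the map $p\mapsto\delta_p-\delta_{p_0}\in\F(M')$ from the image of $M'$ to $M$ by the Lee--Naor theorem. The induced operators factor $\F(M')$ through $\F(M)$, with a constant independent of $E$.
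\end{proof}

\subsection{The Heisenberg group}

We identify $\HH$ with $\R^3$, seen as the space of $1$-jets of functions of one variable. A Lipschitz curve $(x(t),y(t),z(t))$ is \emph{horizontal} if $\dot z=y\dot x$ a.e., and its speed is $(\dot x^2+\dot y^2)^{1/2}$. The distance $d$ is the infimum of the lengths of horizontal curves joining two points. The space $(\HH,d)$ is doubling, and we denote by $C_0$ a Lee--Naor factor valid for all its subsets.

Translations along the $x$ and $z$ axes are isometries, and the dilation $D_r(x,y,z):=(rx,ry,r^2z)$ multiplies distances by $r$. The coordinate $x$ is $1$-Lipschitz. Moving parallel to the $y$ axis and then around a square, one gets
\begin{equation}\label{eq_vert}
d\big((x,y,z),(x,y',z')\big)\le|y-y'|+4|z-z'|^{1/2}.
\end{equation}

If $g\colon\R\to\R$ has a Lipschitz derivative, then its \emph{jet} $t\mapsto(t,g'(t),g(t))$ is a horizontal curve of speed $(1+g''^2)^{1/2}$. The map
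\[
\tau_g(x,y,z):=(x,\,y+g'(x),\,z+g(x))
\]
preserves horizontality and multiplies speeds by at most $1+\|g''\|_\infty$. Its inverse is $\tau_{-g}$, so that
\begin{equation}\label{eq_shear}
\Lip\,\tau_g\le1+\|g''\|_\infty,\qquad \Lip\,\tau_g^{-1}\le1+\|g''\|_\infty .
\end{equation}

By a \emph{line} we always mean the jet of an affine function,
\[
\lambda_{y,\zeta}(t):=(t,\,y,\,\zeta+ty).
\]
The lines are the level sets of the pair $(y,\zeta)$, where $\zeta:=z-xy$, and we will sometimes write a function on $\HH$ in the variables $(x,y,\zeta)$. On the plane $\{x=0\}$ one has $\zeta=z$. Along every horizontal curve
\begin{equation}\label{eq_zeta}
\dot\zeta=-x\dot y.
\end{equation}

\section{Circuits}\label{sec_circ}

In this section and in the next one we fix a finite metric space $S=\{1,\dots,N\}$, $N\ge2$, with a distance $\rho\le1$. Let $\rho_0$ be the least nonzero value of $\rho$. We put $E:=\F(S)$ and $e_v:=\delta_v-\delta_1$, so that
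\[
\|e_v\|\le1,\qquad \|e_u-e_v\|=\rho(u,v).
\]
We also fix a Euclidean norm $|\cdot|$ on $E$ satisfying $\|\cdot\|\le|\cdot|$.

\begin{definition}\label{def_circ}
Let $\eps>0$. An \emph{$\eps$-circuit} consists of a positive integer $w$, a number $R>0$, and
\begin{itemize}
\item finitely many distinct lines $\lambda_i$, $i\in I$, with weights $m_i\ge0$, $\sum_i m_i=1$;
\item positive measures $\mu_v$, $v\in S$, of equal total mass, concentrated on the points $\lambda_i(0)$;
\item a $10$-Lipschitz map $\Phi\colon\HH\to E$ vanishing for $|x|\ge w$, such that each $\Phi\circ\lambda_i$ is affine between consecutive integers.
\end{itemize}
We require that
\begin{gather}
\int\Phi\,d(\mu_u-\mu_v)=e_u-e_v\quad\text{for all }u,v\in S,\label{eq_C1}\\
\sum_i m_i\int_\R|(\Phi\circ\lambda_i)'|^2\,dt\le\eps/R.\label{eq_C2}
\end{gather}
We also require that for all $u\ne v$ there be step functions $h_i$ supported in $[-w,w]$ which satisfy
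\begin{equation}\label{eq_C3}
\sum_i m_ih_i=0,\qquad \sum_i m_i\int_\R h_i^2\,dt\le R,
\end{equation}
and, for every Lipschitz $f\colon\HH\to\R$,
\begin{equation}\label{eq_C4}
\Big|\int f\,d(\mu_u-\mu_v)-\sum_i m_i\int_\R h_i\,(f\circ\lambda_i)'\,dt\Big|\le3\rho(u,v)\,\Lip f.
\end{equation}
\end{definition}

\begin{remark}
Condition~\eqref{eq_C4} means that $\mu_v$ can be carried to $\mu_u$ at cost $3\rho(u,v)$, provided the fluxes $m_ih_i$ along the lines are not paid for. These fluxes may be very expensive. What matters is that, by~\eqref{eq_C2} and~\eqref{eq_C3}, the product of their energy and the energy of $\Phi$ is small.
\end{remark}

\begin{remark}\label{rem_norm}
The normalization $\sum_i m_i=1$ is no restriction. The other conditions are preserved if $m_i$, $h_i$, $R$ are replaced by $cm_i$, $h_i/c$, $R/c$ with $c>0$.
\end{remark}

\begin{proposition}\label{prop_circ}
For every $\eps>0$ there is an $\eps$-circuit.
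\end{proposition}

The map $\Phi$ will be a sum of blocks, which we describe first. Choose a closed tour $v_0,v_1,\dots,v_M=v_0$ in $S$, with distinct consecutive terms, in which every ordered pair of distinct points occurs as some $(v_j,v_{j+1})$. Put
\[
t_0:=0,\qquad t_{j+1}:=t_j+\rho(v_j,v_{j+1}),\qquad T:=t_M.
\]
We use three continuous piecewise affine functions on $\R$.
\begin{itemize}
\item $\psi\colon\R\to E$ is $T$-periodic, affine on each $[t_j,t_{j+1}]$, and $\psi(t_j)=e_{v_j}$. It is $1$-Lipschitz.
\item $\varphi\colon\R\to E$ equals $e_v$ on $[v-1/4,v+1/4]$ for $v\in S$, is affine between these intervals and is constant on the two remaining half-lines. It is $2$-Lipschitz.
\item $\chi\colon\R\to[0,1]$ equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$ and is affine in between.
\end{itemize}
The values of $\varphi$ and $\psi$ lie in the convex hull of the $e_v$, which contains $0$ and has diameter at most $1$.

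\begin{lemma}\label{lm_block}
Let $0<s\le a$ and $w\ge(N+1)a$. Define the \emph{block}
\[
B(x,y,\zeta):=s\,\chi\Big(\frac xw\Big)\chi\Big(\frac{\zeta}{ws}\Big)
\Big[\chi\Big(\frac xa\Big)\varphi\Big(\frac{\zeta}{as}\Big)+\Big(1-\chi\Big(\frac xa\Big)\Big)\psi\Big(\frac ys\Big)\Big].
\]
Then the following assertions hold.
\begin{itemize}
\item[(i)] $B$ is $10$-Lipschitz on $\HH$ and vanishes outside the \emph{box} $\{|x|\le2w,\ |\zeta|\le2ws\}$.
\item[(ii)] For $v\in S$ one has $B=se_v$ on the \emph{plateau} $\{|x|\le a,\ |\zeta-vas|\le as/4\}$.
\item[(iii)] For every line $\lambda$, the function $B\circ\lambda$ is piecewise affine with corners among $\pm a,\pm2a,\pm w,\pm2w$, and $\int\|(B\circ\lambda)'\|^2\,dt\le4s^2/a$.
\item[(iv)] If $\lambda=\lambda_{y,\zeta}$ with $y\in s(t_j+T\Z)$ and $\zeta=v_jas$ for some $j$, then $\int\|(B\circ\lambda)'\|^2\,dt\le2s^2/w$.
\end{itemize}
\end{lemma}

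\begin{proof}
In the variables $(x,y,\zeta)$ we have $\|\partial_xB\|\le s/w+s/a\le2$, $\|\partial_yB\|\le1$, and
\[
|x|\,\|\partial_\zeta B\|\le\frac{|x|}{w}\chi\Big(\frac xw\Big)+\frac{2|x|}{a}\chi\Big(\frac xa\Big)\le6.
\]
Together with~\eqref{eq_zeta} this gives~(i), while (ii) is immediate.

Along a line, $y$ and $\zeta$ are constant. Thus the derivative of $B\circ\lambda$ has norm at most $s/a$ for $a<|t|<2a$, at most $s/w$ for $w<|t|<2w$, and vanishes elsewhere. This proves~(iii). On the lines in~(iv) both $\varphi$ and $\psi$ take the value $e_{v_j}$, so that $B(\lambda(t))=s\chi(t/w)e_{v_j}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_circ}]
\emph{Step 1. Parameters.} Put $\eta:=\rho_0/32$ and $K:=N/\rho_0$, and fix $n$ such that $T\sqrt{2N/n}\le\rho_0/2$. Let $Q\ge\max(N+1,K)$ be an integer, to be chosen at the end.

We define positive integers $s_k,a_k,w_k$ for $k=1,\dots,n$, starting from the smallest scale. Let $\theta_1:=0$, $s_1=a_1:=1$ and $w_1:=Q$. For $k\ge2$ put $\theta_k:=3w_{k-1}s_{k-1}$. Take a multiple $s_k$ of $s_{k-1}$ such that
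\begin{equation}\label{eq_sk}
2\theta_k\le\eta^2s_k^2.
\end{equation}
Then take $a_k\ge s_k^2$ so large that
\begin{equation}\label{eq_ak}
s_k^2/a_k\le s_l^2/w_l\quad\text{for all }l<k,
\end{equation}
and put $w_k:=Qa_k$. Let $B_k$ be the block with parameters $s_k,a_k,w_k$, and let $w:=2w_n$.

\emph{Step 2. The map $\Phi$.} For $\omega=(\omega_1,\dots,\omega_n)\in S^n$ put
\[
b_k(\omega):=\sum_{l>k}(\omega_la_ls_l+\theta_l),\qquad c_k(\omega):=b_k(\omega)+\omega_ka_ks_k.
\]
Here $b_k$ depends only on $\omega_{>k}:=(\omega_{k+1},\dots,\omega_n)$, and $b_{k-1}=c_k+\theta_k$. Define
\[
\Phi(x,y,\zeta):=\sum_{k=1}^n\ \sum_{\omega_{>k}}B_k\big(x,y,\zeta-b_k(\omega)\big).
\]
The summands form a tree: the block indexed by $(k,\omega_{>k})$, $k\ge2$, has one child for each value of $\omega_k$. The box of this child is
\begin{equation}\label{eq_child}
\{|x|\le2w_{k-1},\quad \theta_k/3\le\zeta-c_k(\omega)\le5\theta_k/3\}.
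\end{equation}
By~\eqref{eq_sk} and the inequality $a_k\ge s_k^2$, this box lies in the interior of the plateau of the parent centered at the height $\zeta=c_k(\omega)$. Note that it does not meet that height.

Distinct plateaus of a block are disjoint, and so are their ranges of $\zeta$. Hence the sets obtained by removing from each box its plateaus are pairwise disjoint. Along a horizontal curve, therefore, at almost every time at most one summand has a nonzero derivative. So $\Phi$ is $10$-Lipschitz. It vanishes for $|x|\ge w$, and along any line it is affine between consecutive integers.

We record two more consequences of~\eqref{eq_child}. First, the only blocks whose boxes meet the height $\zeta=c_k(\omega)$ are the block $(k,\omega_{>k})$ and its ancestors. In particular,
\begin{equation}\label{eq_value}
\Phi\big(0,y,c_k(\omega)\big)=\sum_{l\ge k}s_le_{\omega_l}.
\end{equation}
Second, $|c_1(\omega)-c_k(\omega)|\le2\theta_k$, so that by~\eqref{eq_vert} and~\eqref{eq_sk}
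\begin{equation}\label{eq_shift}
d\big((0,y,c_k(\omega)),(0,y,c_1(\omega))\big)\le4\eta s_k.
\end{equation}

\emph{Step 3. Measures, lines and weights.} A \emph{site} of level $k$ is a pair $(\omega_{>k},q)$, where $q$ is an integer with $0\le q<s_n/s_k$. There are $N_k:=N^{n-k}s_n/s_k$ such sites. Put $A_k:=1/(ns_kN_k)$ and
\[
\mu_v:=\sum_{k=1}^nA_k\sum_{(\omega_{>k},q)}\delta_{(0,\ qTs_k,\ b_k(\omega)+va_ks_k)}.
\]
These measures have equal masses, and~\eqref{eq_C1} follows from~\eqref{eq_value}.

The \emph{active lines} of level $k$ are the lines $\lambda_{y,\zeta}$ with
\[
y=s_k(qT+t_j),\qquad\zeta=b_k(\omega)+v_ja_ks_k,
\]
where $(\omega_{>k},q)$ is a site of level $k$ and $0\le j\le M$. There are at most $(M+1)N_k$ of them. Active lines of different levels are distinct, since their heights $\zeta$ differ. We give each active line of level $k$ the weight
\[
m^{(k)}:=\frac{a_k}{s_k^2N_k}.
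\]
To these lines we add, with weight zero, the other lines passing through atoms of the measures $\mu_v$.

Let $\lambda$ be an active line of level $k$. Lemma~\ref{lm_block}(iv) applies to the block of level $k$ met by $\lambda$. Lemma~\ref{lm_block}(iii) and~\eqref{eq_ak} apply to the ancestors of this block. All the other blocks vanish on $\lambda$. Hence $\int\|(\Phi\circ\lambda)'\|^2\,dt\le4n^2s_k^2/w_k$. Summing over all lines, we obtain
\begin{equation}\label{eq_energy}
\sum_im_i\int\|(\Phi\circ\lambda_i)'\|^2\,dt\le4(M+1)n^2\sum_{k=1}^n\frac{a_k}{w_k}=\frac{4(M+1)n^3}{Q}.
\end{equation}

\emph{Step 4. The fluxes.} Fix $u\ne v$, and $j$ such that $(v_j,v_{j+1})=(u,v)$. For a site of level $k$ put
\begin{gather*}
y_0:=qTs_k,\qquad y_1:=y_0+s_kt_j,\qquad y_2:=y_1+s_k\rho(u,v),\\
z_u:=b_k(\omega)+ua_ks_k,\qquad z_v:=b_k(\omega)+va_ks_k.
\end{gather*}
The lines $\lambda:=\lambda_{y_1,z_u}$ and $\tilde\lambda:=\lambda_{y_2,z_v}$ are active. At the time
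\[
t_*:=a_k(u-v)/\rho(u,v),\qquad|t_*|\le Ka_k,
\]
their $z$ coordinates coincide, whence $d(\lambda(t_*),\tilde\lambda(t_*))\le s_k\rho(u,v)$.

For $f$ with $\Lip f\le1$ write
\[
f(0,y_0,z_u)-f(0,y_0,z_v)=P_1+P_2+P_3,
\]
where
\begin{align*}
P_1&:=\int_0^{t_*}\big((f\circ\tilde\lambda)'-(f\circ\lambda)'\big)\,dt,\\
P_2&:=\big[f(\lambda(t_*))-f(\tilde\lambda(t_*))\big]+\big[f(0,y_2,z_v)-f(0,y_1,z_v)\big],\\
P_3&:=\big[f(0,y_0,z_u)-f(0,y_1,z_u)\big]-\big[f(0,y_0,z_v)-f(0,y_1,z_v)\big].
\end{align*}
We obtain $\int f\,d(\mu_u-\mu_v)$ on multiplying by $A_k$ and summing over all levels and sites.

The terms $P_1$ define the functions $h_i$. On the two lines used by a site of level $k$, we let $m_ih_i$ equal $\pm A_k$ between $0$ and $t_*$, with the opposite signs dictated by $P_1$. Everywhere else $h_i:=0$. Different sites use different lines. Thus $\sum_im_ih_i=0$, the supports lie in $[-w,w]$, and
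\begin{equation}\label{eq_R}
\sum_im_i\int h_i^2\,dt\le\sum_{k=1}^n\frac{2N_kA_k^2Ka_k}{m^{(k)}}=\frac{2K}{n}=:R.
\end{equation}

Since $|P_2|\le2s_k\rho(u,v)$, the terms $P_2$ contribute at most $2\rho(u,v)$.

To estimate the terms $P_3$, put $f_\omega(y):=f(0,y,c_1(\omega))$, so that $|f_\omega'|\le1$. Let $\EE$ denote the uniform average over $\omega\in S^n$. Replace $f(0,y,z_u)$ by the average of $f_\omega(y)$ over all $\omega$ with the given $\omega_{>k}$ and with $\omega_k=u$, and do the same for $v$. By~\eqref{eq_shift}, this changes the total contribution of the terms $P_3$ by at most $16\eta=\rho_0/2$. After the replacement the contribution equals
\[
-\frac1{ns_n}\int_0^{Ts_n}\EE\Big[f_\omega'(y)\sum_{k=1}^n\xi_k(\omega)1_{Y_k}(y)\Big]dy,
\qquad \xi_k:=N\big(1_{\{\omega_k=u\}}-1_{\{\omega_k=v\}}\big),
\]
where $Y_k$ is the union over $q$ of the intervals $[y_0,y_1]$ of level $k$. The $\xi_k$ are independent, with $\EE\xi_k=0$ and $\EE\xi_k^2=2N$. By the Cauchy--Schwarz inequality the last integral expression is bounded in absolute value by $T\sqrt{2N/n}\le\rho_0/2$. This proves~\eqref{eq_C4}.

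\emph{Step 5. Conclusion.} The numbers $n$, $M$, $R$ and the norm $|\cdot|$ do not depend on $Q$. So~\eqref{eq_energy} gives~\eqref{eq_C2} once $Q$ is large enough. It remains to normalize the weights as in Remark~\ref{rem_norm}.
\end{proof}

\section{Nested horizontal curves}\label{sec_nest}

We now remove the fluxes along the lines from~\eqref{eq_C4}.

\begin{proposition}\label{prop_nest}
There are finitely supported measures $\nu_v$, $v\in S$, on $\HH$ of equal total mass, a $52C_0$-Lipschitz map $\Psi\colon\HH\to E$, and a number $\theta\in[1/2,1]$ such that for all $u,v\in S$
\[
\|\nu_u-\nu_v\|\le7\rho(u,v),\qquad
\Big\|\int\Psi\,d(\nu_u-\nu_v)-\theta(e_u-e_v)\Big\|\le\frac{\rho(u,v)}4 .
\]
\end{proposition}

This will follow from Lemmata~\ref{lm_lip}, \ref{lm_pair} and~\ref{lm_cost} below. Fix $\eps\in(0,1/64]$ with $2\eps^{1/4}\le\rho_0/2$, and an $\eps$-circuit. From now on we use only the properties listed in Definition~\ref{def_circ}, and the auxiliary notation of the preceding proof is discarded. We begin by bending the lines into periodic curves.

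\begin{lemma}\label{lm_per}
There are an even integer $\ell>2w$ with $R\ell\ge1$, and $\ell$-periodic $C^1$ functions $g_i$, $i\in I$, with $g_i''$ constant between consecutive integers, whose jets $\gamma_i$ have the following properties. They are at positive distance from each other, $\gamma_i=\lambda_i$ on $[-w,w]$, and
\begin{equation}\label{eq_per}
\sum_im_i\int_{-\ell/2}^{\ell/2}\big(|g_i''|^2+|(\Phi\circ\gamma_i)'|^2\big)\,dt\le2\eps/R.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma$ be the odd $8$-periodic $C^1$ function whose derivative equals $1$ on $[-1,1]$, equals $-1$ on $[3,5]$, and is affine on $[1,3]$ and on $[5,7]$. At the zeros of $\sigma'$ one has $|\sigma|=3/2$. Write $\lambda_i=\lambda_{y_i,\zeta_i}$. For a large integer $\kappa\ge w$ put
\[
\ell:=8\kappa,\qquad g_i(t):=\zeta_i+y_i\,\kappa\,\sigma(t/\kappa).
\]
Then $\gamma_i=\lambda_i$ on $[-w,w]$, and hence $\Phi\circ\gamma_i=\Phi\circ\lambda_i$. The integral of $|g_i''|^2$ over a period is $4y_i^2/\kappa$. So~\eqref{eq_per} follows from~\eqref{eq_C2} for large $\kappa$.

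Suppose that $\gamma_i(t)=\gamma_j(t)$ with $i\ne j$. Then $y_i\ne y_j$, because the lines are distinct. Hence $\sigma'(t/\kappa)=0$, and $|\zeta_i-\zeta_j|=3\kappa|y_i-y_j|/2$. This is impossible for large $\kappa$. Being periodic and disjoint, the curves are at positive distance.
\end{proof}

Let $\alpha_i\colon\R\to E$ be the $\ell$-periodic function equal to $\Phi\circ\gamma_i=\Phi\circ\lambda_i$ on $[-\ell/2,\ell/2]$. It is $10$-Lipschitz and vanishes near $\pm\ell/2$. Fix an integer $n$ with
\begin{equation}\label{eq_n}
R\ell/\sqrt\eps\le n\le2R\ell/\sqrt\eps.
\end{equation}
The last parameter is a small number $r>0$ such that $1/r$ is a multiple of $\ell$. The constants implied by the symbol $O(\cdot)$ may depend on everything chosen so far, but not on $r$.

For $k=1,\dots,n$, the \emph{cells} of level $k$ are the $1/(\ell r^k)$ consecutive intervals of length $\ell r^k$ into which $[0,1]$ is divided. Thus the scales now decrease with $k$. Put $x_k:=x/r^k-\ell/2$. When $x$ runs over a cell of level $k$, the variable $x_k$ runs over $[-\ell/2,\ell/2]$ modulo $\ell$.

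For $\omega\in I^n$ let
\[
G_k^\omega(x):=\sum_{j=1}^kr^{2j}g_{\omega_j}(x_j),\qquad G_0^\omega:=0,
\]
and let $\Gamma_k^\omega$ be the jet of $G_k^\omega$. Define $\Psi_k^\omega\colon[0,1]\to E$ by $\Psi_0^\omega:=0$ and
\[
\Psi_k^\omega(x):=\Psi_{k-1}^\omega(x)+r^k\beta_k^\omega(x)\,\alpha_{\omega_k}(x_k),
\]
where
\[
\beta_k^\omega(x):=\begin{cases}1,&\text{if }|(G_{k-1}^\omega)''(x)|^2+|(\Psi_{k-1}^\omega)'(x)|^2\le1,\\ 0,&\text{otherwise.}\end{cases}
\]
The functions $g_i''$ and $\alpha_i'$ are constant between consecutive integers, and $1/r$ is a multiple of $\ell$. By induction, $(G_{k-1}^\omega)''$, $(\Psi_{k-1}^\omega)'$ and $\beta_k^\omega$ are therefore constant inside each cell of level $k$. Also, $\Psi_k^\omega$ is continuous, since $\alpha_{\omega_k}(x_k)$ vanishes near the ends of the cells.

The function $\beta_k^\omega$ depends only on $\omega_{<k}:=(\omega_1,\dots,\omega_{k-1})$. We call a cell of level $k$ \emph{good} for $\omega_{<k}$, if $\beta_k^\omega=1$ on it. From now on $\EE$ is the expectation when the $\omega_k$ are independent and equal $i$ with probability $m_i$.

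\begin{lemma}\label{lm_mart}
For all $k$ and $\omega$ the map $\Psi_k^\omega$ is $11$-Lipschitz, and
\begin{equation}\label{eq_tail}
d\big(\Gamma_k^\omega(x),\Gamma_n^\omega(x)\big)+\|\Psi_k^\omega(x)-\Psi_n^\omega(x)\|=O(r^{k+1}).
\end{equation}
Moreover,
\begin{equation}\label{eq_mart}
\EE\int_0^1\big(|(G_k^\omega)''|^2+|(\Psi_k^\omega)'|^2\big)\,dx\le\frac12,
\end{equation}
and the number $\theta:=\frac1n\sum_{k=1}^n\EE\int_0^1\beta_k^\omega\,dx$ belongs to $[1/2,1]$.
\end{lemma}

\begin{proof}
On a good cell $\|(\Psi_k^\omega)'\|\le1+10$, while on the other cells $\Psi_k^\omega=\Psi_{k-1}^\omega$. This gives the first claim by induction.

The points $\Gamma_k^\omega(x)$ and $\Gamma_n^\omega(x)$ differ by $O(r^{k+1})$ in $y$ and by $O(r^{2k+2})$ in $z$. So~\eqref{eq_tail} follows from~\eqref{eq_vert} and the boundedness of the $\alpha_i$.

The $k$-th increment of the pair $\big((G_k^\omega)'',(\Psi_k^\omega)'\big)$ is $\big(g_{\omega_k}''(x_k),\beta_k^\omega\alpha_{\omega_k}'(x_k)\big)$. It has mean zero on each cell of level $k$, and the previous increments are constant there. Hence the increments are orthogonal in $L^2([0,1];\R\times E)$. By~\eqref{eq_per} and~\eqref{eq_n}, the left-hand side of~\eqref{eq_mart} is at most $2n\eps/(R\ell)\le4\sqrt\eps\le1/2$. The bound on $\theta$ follows by the Chebyshev inequality.
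\end{proof}

Let $J$ be a cell of level $k$ with center $x_J$, good for $\omega_{<k}$. Let $\tilde G$ be the $C^1$ function which equals $G_{k-1}^\omega$ on $J$ and is affine on each side of $J$. Then $\|\tilde G''\|_\infty\le1$. Define the \emph{chart}
\[
T_J^\omega(p):=\tau_{\tilde G}\big(D_{r^k}(p)+(x_J,0,0)\big),\qquad p\in\HH,
\]
which depends only on $J$ and $\omega_{<k}$. By~\eqref{eq_shear} and by direct substitution,
\begin{gather}
\tfrac12r^kd(p,p')\le d\big(T_J^\omega(p),T_J^\omega(p')\big)\le2r^kd(p,p'),\label{eq_chart1}\\
T_J^\omega\big(\gamma_{\omega_k}(t)\big)=\Gamma_k^\omega(x_J+r^kt)\quad\text{for }|t|\le\ell/2.\label{eq_chart2}
\end{gather}

\begin{lemma}\label{lm_lip}
If $r$ is small enough, there is a $52C_0$-Lipschitz map $\Psi\colon\HH\to E$ such that $\Psi(\Gamma_n^\omega(x))=\Psi_n^\omega(x)$ for all $\omega\in I^n$ and $x\in[0,1]$.
\end{lemma}

\begin{proof}
Let $p:=\Gamma_n^\omega(x)$ and $p':=\Gamma_n^{\omega'}(x')$. By the Lee--Naor theorem it suffices to prove that
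\[
\|\Psi_n^\omega(x)-\Psi_n^{\omega'}(x')\|\le52\,d(p,p').
\]
Since $|x-x'|\le d(p,p')$, the case $\omega=\omega'$ follows from Lemma~\ref{lm_mart}. Otherwise let $k$ be the first index with $\omega_k\ne\omega_k'$, and put $p_k:=\Gamma_k^\omega(x)$, $p_k':=\Gamma_k^{\omega'}(x')$.

The curves $\Gamma_k^\omega$ and $\Gamma_k^{\omega'}$ are the images of $\gamma_{\omega_k}$ and $\gamma_{\omega_k'}$ under one and the same map. This map is composed of a translation in $x$, the dilation $D_{r^k}$, and $\tau_{G_{k-1}^\omega}$. Now $\|(G_{k-1}^\omega)''\|_\infty\le n\max_i\|g_i''\|_\infty$, and this bound does not depend on $r$. By Lemma~\ref{lm_per} and~\eqref{eq_shear}, we have $d(p_k,p_k')\ge cr^k$ with $c>0$ independent of $r$. In view of~\eqref{eq_tail}, for small $r$ we get
\begin{gather*}
d(p_k,p_k')\le2d(p,p'),\\
\|\Psi_n^\omega(x)-\Psi_k^\omega(x)\|+\|\Psi_n^{\omega'}(x')-\Psi_k^{\omega'}(x')\|\le d(p,p').
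\end{gather*}
Next, $\Psi_{k-1}^\omega=\Psi_{k-1}^{\omega'}$, and the values of this function at $x$ and $x'$ differ by at most $11d(p,p')$.

It remains to compare the two summands of level $k$. Suppose first that $x$ and $x'$ lie in different cells. Both summands are $10$-Lipschitz and vanish at an end of a cell lying between $x$ and $x'$, so they differ by at most $10|x-x'|$. If $x$ and $x'$ lie in a common cell which is not good, both summands vanish. Finally, let them lie in a common good cell $J$. By~\eqref{eq_chart2}, the summands are the values of $r^k\Phi\circ(T_J^\omega)^{-1}$ at $p_k$ and $p_k'$. By~\eqref{eq_chart1}, they differ by at most $20d(p_k,p_k')\le40d(p,p')$. Adding up, we get the constant $1+11+40=52$.
\end{proof}

Define the measures
\[
\nu_v:=\frac\ell n\sum_{k=1}^n\EE\sum_J(T_J^\omega)_\#\mu_v,
\]
the inner sum being taken over the cells of level $k$ which are good for $\omega_{<k}$. They are finitely supported and have equal masses.

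\begin{lemma}\label{lm_pair}
One has $\int\Psi\,d(\nu_u-\nu_v)=\theta(e_u-e_v)+O(r)$.
\end{lemma}

\begin{proof}
Fix $k$, $\omega_{<k}$, a good cell $J$ of level $k$, and $i\in I$. Complete $\omega_{<k}$ to a word $\omega$ with $\omega_k=i$. By~\eqref{eq_chart2}, $T_J^\omega(\lambda_i(0))=\Gamma_k^\omega(x_J)$. Lemma~\ref{lm_lip} and~\eqref{eq_tail} then give
\[
\Psi\big(T_J^\omega(\lambda_i(0))\big)=\Psi_{k-1}^\omega(x_J)+r^k\Phi(\lambda_i(0))+O(r^{k+1}).
\]
The first term on the right does not depend on $i$, and $\mu_u-\mu_v$ has total mass zero. So by~\eqref{eq_C1}
\[
\int\Psi\circ T_J^\omega\,d(\mu_u-\mu_v)=r^k(e_u-e_v)+O(r^{k+1}).
\]
The number of good cells of level $k$ is $(\ell r^k)^{-1}\int_0^1\beta_k^\omega\,dx$, and the claim follows by summation.
\end{proof}

\begin{lemma}\label{lm_cost}
One has $\|\nu_u-\nu_v\|\le6\rho(u,v)+2\eps^{1/4}+O(r)$.
\end{lemma}

\begin{proof}
Let $u\ne v$ and $\Lip f\le1$. Take the functions $h_i$ given by Definition~\ref{def_circ}. We apply~\eqref{eq_C4} to each function $f\circ T_J^\omega$, whose Lipschitz constant is at most $2r^k$. Recall that $\lambda_i=\gamma_i$ on the support of $h_i$, and that there are $1/(\ell r^k)$ cells of level $k$. Using~\eqref{eq_chart2} and changing variables, we get
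\[
\Big|\int f\,d(\nu_u-\nu_v)-W\Big|\le6\rho(u,v),
\]
where, with $h_i$ extended $\ell$-periodically from $[-\ell/2,\ell/2]$,
\[
W:=\frac\ell n\sum_{k=1}^n\EE\int_0^1H_k^\omega\,(f\circ\Gamma_k^\omega)'\,dx,\qquad
H_k^\omega(x):=\beta_k^\omega(x)\,h_{\omega_k}(x_k).
\]
The step function $H_k^\omega$ vanishes near the ends of the cells of level $k$, and its total variation is $O(r^{-k})$. Integrating by parts and using~\eqref{eq_tail}, we may replace $\Gamma_k^\omega$ by $\Gamma_n^\omega$ at the price of an error $O(r)$, uniformly in $f$. Thus
\[
W=\frac\ell n\,\EE\int_0^1\Big(\sum_{k=1}^nH_k^\omega\Big)(f\circ\Gamma_n^\omega)'\,dx+O(r).
\]
Recall that $\beta_k^\omega$ depends only on $\omega_{<k}$, and that $\sum_im_ih_i=0$. So for each $x$ the conditional expectation of $H_k^\omega(x)$ given $\omega_{<k}$ is zero. Hence the $H_k^\omega$ are orthogonal, and by~\eqref{eq_C3}
\[
\EE\int_0^1\Big(\sum_{k=1}^nH_k^\omega\Big)^2dx\le\frac{nR}{\ell}.
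\]
On the other hand, $|(f\circ\Gamma_n^\omega)'|^2\le1+|(G_n^\omega)''|^2$. By~\eqref{eq_mart}, the mean value of this quantity is at most $3/2$. The Cauchy--Schwarz inequality and~\eqref{eq_n} now yield
\[
|W|\le2\sqrt{R\ell/n}+O(r)\le2\eps^{1/4}+O(r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_nest}]
Since $2\eps^{1/4}\le\rho_0/2$, it is enough to take $r$ sufficiently small in Lemmata~\ref{lm_lip}, \ref{lm_pair} and~\ref{lm_cost}.
\end{proof}

\section{Universal groups}

We can now state and prove the main result.

\begin{theorem}\label{th_main}
The Heisenberg group is universal. That is, there is a constant $C$ such that for every finite-dimensional normed space $E$ one can find linear operators $U\colon E\to\F(\HH)$ and $V\colon\F(\HH)\to E$ with
\[
VU=\id,\qquad\|U\|\,\|V\|\le C.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{lm_reduce}(i) we may assume that $E=\F(S)$ for a finite metric space $S$, and by rescaling that $S$ has diameter at most $1$. Take $\nu_v$, $\Psi$ and $\theta$ from Proposition~\ref{prop_nest}. The map $v\mapsto\nu_v-\nu_1$ induces an operator $U\colon E\to\F(\HH)$ with $\|U\|\le7$. The map $\Psi$ induces an operator $V\colon\F(\HH)\to E$ with $\|V\|\le52C_0$.

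The operator $VU-\theta\,\id$ is induced by a $1/4$-Lipschitz map on $S$, so its norm is at most $1/4\le\theta/2$. By Remark~\ref{rem_pert}, $E$ factors through $\F(\HH)$ with constant $4\cdot7\cdot52\,C_0$.
\end{proof}

\begin{corollary}\label{co_cotype}
The space $\F(\HH)$ has no finite cotype, and for every $\eps>0$ it contains a $(1+\eps)$-isomorphic copy of every finite-dimensional normed space. Every finite metric space embeds with distortion at most $1+\eps$ in the space of finitely supported probability measures on $\HH$ with the $1$-Wasserstein distance.
\end{corollary}

\begin{proof}
By Theorem~\ref{th_main}, $\F(\HH)$ contains the spaces $\ell_\infty^k$ uniformly, and so has no finite cotype. By the Maurey--Pisier theorem~\cite{MP}, such a space contains them $(1+\eps)$-isomorphically for every $\eps>0$. Finite-dimensional normed spaces embed almost isometrically, and finite metric spaces isometrically, in the spaces $\ell_\infty^k$.

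Finally, a finite subset of $\F(\HH)$ can be approximated by finitely supported measures. Adding a common positive measure to them and dividing by the total mass, we obtain probability measures. This multiplies all mutual distances by the same factor.
\end{proof}

\begin{corollary}\label{co_groups}
Every non-abelian Carnot group with a Carnot--Carath\'eodory distance is universal. So is every finitely generated nilpotent group which is not virtually abelian, with a word metric.
\end{corollary}

\begin{proof}
Let $\GG$ be a Carnot group with strata $V_1,\dots,V_s$, $s\ge2$. Choose a hyperplane $W\subset V_2$, and let $K$ be the normal subgroup with Lie algebra $W\oplus V_3\oplus\dots\oplus V_s$. The quotient $\GG':=\GG/K$, with the quotient distance, is a Carnot group of step two. Two horizontal vectors with nonzero bracket generate a subgroup of $\GG'$ isomorphic to $\HH$. The induced distance on it is left-invariant and homogeneous, and hence bi-Lipschitz equivalent to $d$. So $\GG'$ is universal by Lemma~\ref{lm_reduce}(ii). If $K$ is trivial, we are done.

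Otherwise let $\pi\colon\GG\to\GG'$ be the projection. By Remark~\ref{rem_pert}, it suffices to find, for each finite $M'\subset\GG'$, an operator $L\colon\F(M')\to\F(\GG)$ of norm at most $2$ such that $\pi_\#L$ is the inclusion in $\F(\GG')$.

Fix a lift $\tilde p$ of each $p\in M'$, and a probability measure on $K$ with a smooth compactly supported density. Let $\kappa_t$ be its image under the dilation by $t$, and let $\sigma_p$ be the image of $\kappa_t$ under $g\mapsto g\tilde p$. Then $\pi_\#\sigma_p=\delta_p$.

Given $p,q\in M'$, choose $k\in K$ such that the distance from $\tilde p$ to $k\tilde q$ equals $d_{\GG'}(p,q)$. Let $\sigma'$ be the image of $\kappa_t$ under $g\mapsto gk\tilde q$. By left invariance, $\|\sigma_p-\sigma'\|\le d_{\GG'}(p,q)$. Since $k$ has no component in $V_1$, its dilate by $1/t$ has Euclidean size $O(t^{-2})$ as $t\to\infty$. Hence $\sigma'-\sigma_q$ has total variation $O(t^{-2})$. Its support has diameter $O(t)$, so $\|\sigma'-\sigma_q\|=O(1/t)$. Thus for large $t$ the map $p\mapsto\sigma_p$ is $2$-Lipschitz on $M'$, and it induces the required $L$.

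For the second assertion we use Pansu's theorem~\cite{Pan}. The rescaled word metrics of a finitely generated nilpotent group converge in the pointed Gromov--Hausdorff sense to a Carnot group with a sub-Finsler distance, which is non-abelian unless the group is virtually abelian. It remains to apply Lemma~\ref{lm_reduce}(ii).
\end{proof}

\appendix

\section{An application to spaces of Lipschitz functions}\label{sec_lip}

It was shown in~\cite{CCD} that, for a large class of finitely generated nilpotent groups, the space of Lipschitz functions on the group is isomorphic to that on its Mal'cev completion. We show here that outside the virtually abelian case the isomorphism class does not depend on the group at all.

Let $(E_j)$ be a sequence of finite-dimensional normed spaces which is dense for the Banach--Mazur distance in each dimension, and in which every term is repeated infinitely often. Put
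\[
C_\infty:=\Big(\bigoplus_jE_j^*\Big)_{\ell_\infty}.
\]
This is the space introduced by W.~B.~Johnson~\cite{Joh}. It contains a complemented copy of the dual of every separable Banach space, and therefore fails the approximation property by~\cite{Enf}.

\begin{theorem}\label{th_lip}
Let $M$ be any of the groups in Corollary~\ref{co_groups}, for instance $M=\HH$. Then $\Lip_0(M)$ is isomorphic to $C_\infty$, and so fails the approximation property. Moreover, $\Lip_0(M)$ contains a complemented copy of $\Lip_0(M')$ for every separable metric space $M'$.
\end{theorem}

\begin{proof}
Let $M'$ be separable. Take an increasing sequence of finite sets $M_j'\subset M'$ which contain the base point and have dense union. Restriction embeds $\Lip_0(M')$ isometrically in $(\bigoplus_j\Lip_0(M_j'))_{\ell_\infty}$. A left inverse of norm one is given by the pointwise limit along a free ultrafilter, followed by extension by continuity. Every countable $\ell_\infty$-sum of finite-dimensional spaces is isomorphic to a complemented subspace of $C_\infty$. Hence so is $\Lip_0(M')$, and in particular so is $\Lip_0(M)$.

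Conversely, by Corollary~\ref{co_groups} and Remark~\ref{rem_pert}, there are finite sets $M_j\subset M$ such that $E_j$ factors through $\F(M_j)$ with a constant independent of $j$. Applying left translations, we may assume that for $i\ne j$ the distance between $M_i$ and $M_j$ exceeds both their diameters. Choose $p_j\in M_j$, and send $p\in M_j$ to $\delta_p-\delta_{p_j}$, regarded as an element of the $j$-th summand of
\[
Z:=\Big(\bigoplus_j\F(M_j)\Big)_{\ell_1}.
\]
This map is $2$-Lipschitz on $\bigcup_jM_j$. As $M$ is doubling, it extends to $M$ by the Lee--Naor theorem. The induced operator $\F(M)\to Z$ is a left inverse of the operator $Z\to\F(M)$ which adds up the components. Hence $(\bigoplus_jE_j)_{\ell_1}$ factors through $\F(M)$. By duality, $C_\infty$ is isomorphic to a complemented subspace of $\Lip_0(M)$.

Each of the spaces $\Lip_0(M)$ and $C_\infty$ is thus complemented in the other, and $C_\infty$ is isomorphic to its own countable $\ell_\infty$-sum. By the Pe{\l}czy\'nski decomposition method, they are isomorphic.
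\end{proof}

\end{document}
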